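# Automatic continuity for theta lifts and Gan–Gross–Prasad pairs in all homological degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real reductive dual pair, we prove that the smooth full theta lift is the Casselman–Wallach globalization of the algebraic full theta lift, and likewise for all higher theta lifts. In particular the algebraic and smooth theta correspondences coincide, including the remaining quaternionic cases. We prove the analogous comparison theorem for the archimedean branching problems $GL_{n+1}\downarrow GL_n$, $O_{n+1}\downarrow O_n$ and $U_{n+1}\downarrow U_n$. This gives the multiplicity one theorem for Harish-Chandra modules.

## 1. Introduction

Let $G$ be a real reductive group with maximal compact subgroup $K$ and Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. A *CW representation* is a smooth Fréchet representation $\pi$ of moderate growth whose $K$-finite vectors $\pi_0$ form a Harish-Chandra module. By the Casselman–Wallach theorem [Wa, Ch. 11], $\pi\mapsto\pi_0$ is an exact equivalence of categories. We write $V\mapsto V^\infty$ for its inverse.

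For a $(\mathfrak g,K)$-module or smooth Fréchet representation $E$, let $H_i(\mathfrak g,K;E)$ be the homology of
$$C_\bullet(\mathfrak g,K;E)=(\wedge^\bullet(\mathfrak g/\mathfrak k)\otimes E)^K .$$
If $E$ has moderate growth, this is its Schwartz homology [CS, Thm. 7.7].

The automatic continuity problem asks whether algebraic and smooth versions of such spaces agree. This is not formal: it fails for Whittaker functionals.

### Theta lifts

Let $(G,G')$ be the preimage in the metaplectic group of a real reductive dual pair. Let $\omega$ be the smooth Weil representation, and $\omega_0\subset\omega$ the Fock model adapted to $K$ and $K'$ as in [Ho]. For a CW representation $\pi$ of $G$, put
$$\Theta_i^{\rm alg}(\pi)=H_i(\mathfrak g,K;\omega_0\otimes\pi_0),\qquad \Theta_i^\infty(\pi)=H_i(\mathfrak g,K;\omega\,\widehat\otimes\,\pi).$$
The usual algebraic full lift of $\pi^\vee$ is $\Theta_0^{\rm alg}(\pi)$. The smooth full lift is the maximal Hausdorff quotient of $\Theta_0^\infty(\pi)$.

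The two theories have been expected to agree since Howe's paper [Ho]; see [SZ2, Conj. 4.2]. The best previous results are these.

- Bao and Sun [BS] proved that the two correspondences of *irreducible* representations agree if the pair has no quaternionic type I factor.
- The algebraic full lift surjects onto the Harish-Chandra module of the smooth one; see [Ho] and, recently, [GW]. Equality is stated in [Zh, Rem. 4.2.2], but I know of no earlier proof.
- Geng and Xue [GX] proved that every $\Theta_i^\infty(\pi)$ is Hausdorff and is a CW representation.

**Theorem A.** *For every real reductive dual pair, every CW representation $\pi$ of $G$ and every $i\ge0$, the module $\Theta_i^{\rm alg}(\pi)$ is a Harish-Chandra module. The natural map identifies it with the $K'$-finite vectors in the maximal Hausdorff quotient of $\Theta_i^\infty(\pi)$.*

The proof does not use [GX]. Combined with that result, the theorem says
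$$\Theta_i^\infty(\pi)=\Theta_i^{\rm alg}(\pi)^\infty .$$

**Corollary A.** *For CW representations $\pi$ of $G$ and $\pi'$ of $G'$, every $(\mathfrak g\times\mathfrak g',K\times K')$-map $\omega_0\to\pi_0\otimes\pi_0'$ extends to a continuous $G\times G'$-map $\omega\to\pi\widehat\otimes\pi'$. In particular, the algebraic and smooth theta correspondences coincide for all dual pairs.*

### Branching laws

Let $(G,H)$ be one of
$$(GL_{n+1}(\mathbb R),GL_n(\mathbb R)),\quad (GL_{n+1}(\mathbb C),GL_n(\mathbb C)),\quad (U(p+1,q),U(p,q)),$$
$$(O(p+1,q),O(p,q)),\quad (O_{n+1}(\mathbb C),O_n(\mathbb C)),$$
or one of the corresponding pairs of special orthogonal groups. Use the standard maximal compact subgroups $K\supset K_H$.

Kobayashi [Ko, Rem. 10.2(4)] raised the automatic continuity problem for a class of pairs containing these. It is known when the representation of $H$ is a character, by the theorem for symmetric spaces [BD]. It is also known for spherical principal series of rank one orthogonal groups [FØ], and for line bundles on real projective spaces [FW].

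In higher degrees, the algebraic homology is finite-dimensional by work of Kitagawa and of Li; see [Li2], whose §7 discusses the comparison with Schwartz homology. The smooth homology for general linear groups is studied in [WZ]. The comparison theorems of [HT] and [CC] concern nilradicals of parabolic subalgebras and do not cover these pairs.

**Theorem B.** *For these pairs, all CW representations $\pi$ of $G$ and $\sigma$ of $H$, and all $i\geq 0$, the natural map*
$$H_i(\mathfrak h,K_H;\pi_0\otimes\sigma_0)\longrightarrow H_i(\mathfrak h,K_H;\pi\,\widehat\otimes\,\sigma)$$
*is an isomorphism of finite-dimensional spaces.*

**Corollary B.** *We have $\operatorname{Hom}_{\mathfrak h,K_H}(\pi_0,\sigma_0)=\operatorname{Hom}_H(\pi,\sigma)$. If $\pi_0$ and $\sigma_0$ are irreducible, this space has dimension at most one.*

### Method

Chen and Zou [CZ, §5], following [APS], study the $p$-adic big theta lift together with all its derived functors. They prove a vanishing statement for induced representations and spread it to a whole category by descending induction on the degree. Related inductions occur in [HT] and [GX].

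We apply their argument to the *cone of the map from the algebraic complex to the smooth complex*, once in each variable. Theorem A is thereby reduced to a Poincaré lemma on a bounded symmetric domain. Theorem B is reduced to a propagation statement for a regular holonomic system, which follows from a lemma on Hermitian matrices.

## 2. Three reductions

Call a map of complexes *good* if it is a quasi-isomorphism and the homology is finite-dimensional. For a vector space, a star denotes the algebraic dual and a prime the continuous dual. We use freely that a finite-dimensional homology group of a Fréchet complex is Hausdorff, by the open mapping theorem.

**Lemma 2.1.** *Let $\mathcal A$ be an abelian category whose objects have finite length. Let $T\to\widehat T$ be a natural transformation between exact functors from $\mathcal A$ to complexes of vector spaces concentrated in a fixed bounded range of degrees. Call $A$ good if $T(A)\to\widehat T(A)$ is good.*

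*Suppose that every simple object embeds in a good object, or that every simple object is a quotient of a good object. Then every object is good.*

*Proof.* Let $h_i(A)$ be the homology of the cone. It vanishes identically for $|i|$ large.

In the first case, assume $h_{i+1}\equiv0$. For $A$ simple, choose $0\to A\to I\to Q\to0$ with $I$ good. The exact sequence
$$h_{i+1}(Q)\to h_i(A)\to h_i(I)$$
gives $h_i(A)=0$. Induction on length gives $h_i\equiv0$, and we descend on $i$.

In the second case, use $0\to Q\to I\to A\to0$ and ascend on $i$. The same inductions, applied to the homology of $T$ with "finite-dimensional" in place of "zero", prove finiteness. ∎

Let $P=K_PS$ be a minimal parabolic subgroup of $G$, where $K_P=K\cap P$ and $S=AN$. Write $\mathfrak b=\operatorname{Lie}P$ and $\mathfrak s=\operatorname{Lie}S$.

**Lemma 2.2.** *Let $E$ be a smooth Fréchet representation of $G$, and $E_0\subset E$ a $(\mathfrak g,K)$-submodule. Assume one of the following.*

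*(a) $C_\bullet(\mathfrak s;E_0\otimes\chi)\to C_\bullet(\mathfrak s;E\otimes\chi)$ is good for every character $\chi$ of $\mathfrak s$.*

*(b) $C_\bullet(\mathfrak b;E_0\otimes F)\to C_\bullet(\mathfrak b;E\otimes F)$ is good for every irreducible finite-dimensional representation $F$ of $P$.*

*Then $C_\bullet(\mathfrak g,K;E_0\otimes\pi_0)\to C_\bullet(\mathfrak g,K;E\widehat\otimes\pi)$ is good for every CW representation $\pi$.*

*Proof.* We first show that, for every irreducible $F$, the map
$$C_\bullet(\mathfrak s;E_0\otimes F)^{K_P}\to C_\bullet(\mathfrak s;E\otimes F)^{K_P}\tag{1}$$
is good. Under (a) this holds because $\mathfrak s$ acts on $F$ by a character and the invariants form a direct summand.

Under (b), recall that a smooth Fréchet or locally finite representation of a compact connected group has the same Lie algebra homology as its space of invariants. Since $\mathfrak b=\mathfrak k_P\ltimes\mathfrak s$, we get natural isomorphisms
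$$H_*(\mathfrak b;U)=H_*(\mathfrak k_P)\otimes H_*\big(C_\bullet(\mathfrak s;U)^{K_P^0}\big)$$
for $U=E_0\otimes F$ and $U=E\otimes F$. Taking $K_P/K_P^0$-invariants in the second factor proves the claim.

Now let $\pi=\operatorname{Ind}_P^GF$, with unnormalized induction. We have $\mathfrak g/\mathfrak k=\mathfrak b/\mathfrak k_P$. By Frobenius reciprocity for $K_P\subset K$, evaluation at $1$ gives compatible isomorphisms of complexes (compare [BW, III.2.5]):
$$C^\bullet(\mathfrak g,K;E_0\otimes\pi_0)\cong C^\bullet(\mathfrak s;E_0\otimes F)^{K_P},\qquad C^\bullet(\mathfrak g,K;E\widehat\otimes\pi)\cong C^\bullet(\mathfrak s;E\otimes F)^{K_P}.$$
Poincaré duality turns these cochain complexes into chain complexes, at the cost of twisting $F$ by a character. So (1) proves the lemma for principal series.

Both complexes are exact functors of $\pi$, because CW representations are nuclear. By Casselman's subrepresentation theorem, every irreducible $\pi$ embeds in a principal series. Apply Lemma 2.1. ∎

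**Lemma 2.3.** *Let $C$ be a subcomplex of a bounded complex $\widehat C$ of Fréchet spaces. If restriction $\widehat C'\to C^*$ is good, then so is $C\to\widehat C$.*

*Proof.* By injectivity on cohomology, a continuous cocycle is a continuous coboundary exactly when it vanishes on the cycles of $C$. The coboundaries are therefore weak-$*$ closed. By the closed range theorem, the differentials of $\widehat C$ have closed range. Hence $H_i(\widehat C)$ is a Fréchet space with dual $H^i(\widehat C')=H_i(C)^*$, which is finite-dimensional. ∎

## 3. Proof of Theorem A

### 3.1. The see-saw group

Howe [Ho, §3] attaches to $(G,G')$ a Hermitian group $M\supset G$ which commutes with $K'$. For irreducible pairs the underlying linear groups are as follows. For general pairs one takes products.

| $G$ | $G'$ | $M$ |
|---|---|---|
| $O(p,q)$ | $Sp_{2n}(\mathbb R)$ | $U(p,q)$ |
| $Sp(p,q)$ | $O^*(2n)$ | $U(2p,2q)$ |
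| $Sp_{2n}(\mathbb R),\ O^*(2n),\ U(r,s)$ | $O(p,q),\ Sp(p,q),\ U(p,q)$ | $G\times G$ |
| $O_p(\mathbb C)$ | $Sp_{2n}(\mathbb C)$ | $O^*(2p)$ |
| $Sp_{2n}(\mathbb C)$ | $O_p(\mathbb C)$ | $Sp_{4n}(\mathbb R)$ |
| $GL_m(\mathbb R),\ GL_m(\mathbb C),\ GL_m(\mathbb H)$ | $GL_n$ over the same algebra | $Sp_{2m}(\mathbb R),\ U(m,m),\ O^*(4m)$ |

If $pq=0$ in the third row, one factor of $M$ acts trivially. We replace $M$ by a connected finite cover acting on $\omega$. We use three standard facts.

**(i)** There is a central element $\zeta\in\mathfrak k_M$ such that $I=\operatorname{ad}\zeta$ is a complex structure on $\mathfrak p_M$, with $\pm i$-eigenspaces $\mathfrak p^\pm$. It acts on the Fock model by $\frac i2(\text{degree}+\text{constant})$.

**(ii)** For each $K'$-type $\gamma$, the module $L_\gamma=\operatorname{Hom}_{K'}(\gamma,\omega_0)$ is zero or an irreducible Harish-Chandra module of $M$. The algebra $\mathfrak p^-$ acts on it locally nilpotently.

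**(iii)** We have $\mathfrak g=\mathfrak m^\iota$ for an involution $\iota$ which commutes with the Cartan involution and satisfies $\iota\zeta=-\zeta$.

Facts (i) and (ii) are the theory of compact dual pairs, as in [Ho, §3]. Fact (iii) is read off from the table. In the third row, $\iota$ exchanges the factors and $\zeta=(\zeta_G,-\zeta_G)$. In the other rows, $\iota$ is defined by the real structure, quaternionic structure, complex structure or polarization whose stabilizer in $M$ is $G$.

By (iii), $\mathfrak p_M=\mathfrak p\oplus I\mathfrak p$ orthogonally. The projection $\mathfrak s\to\mathfrak p$ is bijective, so
$$\mathfrak m_{\mathbb C}=\mathfrak s_{\mathbb C}\oplus\mathfrak q,\qquad \mathfrak q=\mathfrak k_{M,\mathbb C}\oplus\mathfrak p^-.\tag{2}$$
For an irreducible representation $\tau$ of $K_M$, let $N(\tau)=U(\mathfrak m_{\mathbb C})\otimes_{U(\mathfrak q)}\tau$. This is a Harish-Chandra module. By (2),
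$$N(\tau)=U(\mathfrak s_{\mathbb C})\otimes\tau.\tag{3}$$

**Proposition 3.1.** *Let $L$ be a Harish-Chandra module of $M$ on which $\mathfrak p^-$ acts locally nilpotently. Then $C_\bullet(\mathfrak s;L\otimes\chi)\to C_\bullet(\mathfrak s;L^\infty\otimes\chi)$ is good for every character $\chi$ of $\mathfrak s$.*

### 3.2. The bounded domain

Realize $D=M/K_M$ as the open unit ball of the spectral norm on $\mathfrak p^+$ [Sa, Ch. II]. Elements of $\mathfrak m_{\mathbb C}$ define polynomial holomorphic vector fields on $D$.

The next lemma is a form of the known relation between the crown domain and the complexified Iwasawa decomposition [KrS, Ma]. We give a direct proof.

**Lemma 3.2.** *Evaluation $\mathfrak s_{\mathbb C}\to T^{1,0}_zD$ is bijective for every $z\in D$.*

*Proof.* Let $\Sigma$ be the closed set where this fails. It is stable under $S$ and under the local flows of $\mathfrak s_{\mathbb C}$, since these normalize $\mathfrak s_{\mathbb C}$. By (2), it does not meet $D_{\mathbb R}=S\cdot0$.

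Give $D$ the metric defined by the Killing form $B$. The submanifold $D_{\mathbb R}$ is closed and totally geodesic, with normal space $I\mathfrak p$ at $0$. Thus every point of $D$ has the form $s\exp(IX)\cdot0$ with $s\in S$ and $X\in\mathfrak p$, and its distance from $D_{\mathbb R}$ is $|X|$.

Suppose $\Sigma\ne\emptyset$. Then this distance attains its minimum on $\Sigma$ at some point $y=\exp(IX)\cdot0$ with $X\ne0$. Choose $\xi=X+\kappa\in\mathfrak s$ with $\kappa\in\mathfrak k$. Rotate the vector field of $\xi$ by the complex structure of $D$. The derivative at $y$ of half the squared distance along this rotated field is
$$B(e^{-\operatorname{ad}IX}\xi,X)=B\big(X,\cosh(\operatorname{ad}IX)X\big)+B\big(\kappa,\sinh(\operatorname{ad}IX)X\big).$$
The last term vanishes, because $\iota$ fixes $\kappa$ and negates $\sinh(\operatorname{ad}IX)X$. The first term is at least $|X|^2>0$. The flow of the rotated field preserves $\Sigma$, so this contradicts minimality. ∎

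Call a function on $D$ *moderate* if it is $O((1-\|z\|)^{-k})$ for some $k$. Let $\mathcal O_{\rm mod}$ be the algebra of moderate holomorphic functions. It is stable under differentiation, by Cauchy's estimates. It contains every holomorphic function on $D$ with semialgebraic graph, by Łojasiewicz's inequality.

Let $j(g,z)$ be the canonical automorphy factor, with values in the complexification of $K_M$. The group $M$ acts on holomorphic functions $f:D\to\tau^*$ by
$$(gf)(z)=\tau^*(j(g^{-1},z))^{-1}f(g^{-1}z).\tag{4}$$

**Lemma 3.3.** *The continuous dual of $N(\tau)^\infty$ is $\mathcal O_{\rm mod}\otimes\tau^*$, with the $\mathfrak m$-action given by (4). Restriction of a functional to $\tau$ is evaluation at $0$.*

*Proof.* Let $\mathcal H$ be the space of holomorphic functions $D\to\tau^*$ that are square integrable for Lebesgue measure. The action on $D$ and the factor $j$ extend smoothly to $\overline D$. Hence (4) is a continuous Hilbert representation on $\mathcal H$.

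The space $\mathcal H$ is the orthogonal sum of the spaces $\mathcal H_n$ of homogeneous polynomials of degree $n$. Taking derivatives at $0$ identifies $N(\tau)$ with $\bigoplus\mathcal H_n'$, the $K_M$-finite part of $\mathcal H'$. By the Casselman–Wallach theorem, $N(\tau)^\infty$ is the space of smooth vectors of $\mathcal H'$.

Elements of $\mathfrak m$ act by first order operators with polynomial coefficients and change degrees by at most one. Cauchy's estimates on $(1-\frac1{n+2})D$, together with homogeneity, give two bounds:

- the $L^2$-norm and supremum norm on $\mathcal H_n$ agree up to factors polynomial in $n$;
- the norm of any element of $\mathfrak m$ on $\mathcal H_n$ is bounded by a polynomial in $n$.

Moreover $\zeta$ acts on $\mathcal H_n$ by $-in+\text{constant}$. So the smooth vectors of $\mathcal H'$ are exactly the rapidly decreasing sequences in $\prod\mathcal H_n'$, with their usual topology. The dual consists of the series $\sum f_n$ with $\sup_D|f_n|$ of polynomial growth. By Cauchy's formula on circles, these are exactly the Taylor series of moderate holomorphic functions. ∎

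### 3.3. Proof of Proposition 3.1

Every irreducible $L$ is a quotient of some $N(\tau)$. By Lemma 2.1 we may assume $L=N(\tau)$.

*A moderate trivialization.* Let $\mathbf S$ be the connected algebraic subgroup with Lie algebra $\mathfrak s_{\mathbb C}$ in the complexification of the linear group underlying $M$. It acts on the compact dual of $D$. By Lemma 3.2, $D$ lies in the open orbit $\mathbf S\cdot0$, and $\mathbf S\to\mathbf S\cdot0$ is a finite covering. Since $D$ is simply connected, there is a holomorphic map
$$b:D\to\mathbf S,\qquad b(z)\cdot0=z,\quad b(0)=1.$$
Let $k(z)$ be the Levi component of $\exp(-z)b(z)$, which lies in the parabolic subgroup with Lie algebra $\mathfrak q$. Lift $k$ to the complexification of $K_M$, with $k(0)=1$.

Both $b$ and $k$ are semialgebraic, since their graphs are connected components of semialgebraic sets. For $s\in S$ we have $b(s\cdot0)=s$ and $k(s\cdot0)=j(s,0)$.

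The character $\chi$ vanishes on $[\mathfrak s,\mathfrak s]=\mathfrak n$. So $\chi=\sum c_l\,d\alpha_l$ for algebraic characters $\alpha_l$ of $\mathbf S$ and numbers $c_l\in\mathbb C$. Put
$$\Phi(z)=\exp\Big(-\sum_lc_l\log\alpha_l(b(z))\Big)\,\tau^*(k(z)),$$
with the logarithms vanishing at $z=0$.

The entries of $\Phi^{\pm1}$ are moderate. Indeed, $\tau^*(k)^{\pm1}$ and $(\alpha_l\circ b)^{\pm1}$ are semialgebraic, so it suffices to see that $\operatorname{Im}\log(\alpha_l\circ b)$ is bounded. This holds because $D$ is a finite union of connected semialgebraic sets, on each of which $\alpha_l\circ b$ stays in a closed half-plane whose boundary contains $0$.

For $w\in\tau^*$ and $s\in S$ we have
$$s(\Phi w)=\chi(s)\Phi w.$$
On $D_{\mathbb R}$ this is the cocycle identity for $j$. It then holds on $D$, since $D_{\mathbb R}$ is maximally totally real.

By Lemma 3.3, multiplication by $\Phi$ is therefore an isomorphism of $\mathfrak s$-modules
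$$\mathcal O_{\rm mod}\otimes\tau^*\ \cong\ (N(\tau)^\infty\otimes\chi)',$$
where on the left $\mathfrak s$ acts only by vector fields on $\mathcal O_{\rm mod}$.

*The Poincaré lemma.* By Lemma 3.2, a basis of $\mathfrak s$ gives a polynomial frame of the holomorphic tangent bundle of $D$. The inverse of the frame matrix is semialgebraic, hence moderate. So $C^\bullet(\mathfrak s;\mathcal O_{\rm mod})$ is the holomorphic de Rham complex with moderate coefficients.

The radial homotopy preserves moderate growth, since $1-\|tz\|\ge1-\|z\|$ for $0\le t\le1$. Thus this complex has only the constants as cohomology. Since $\Phi(0)=1$, we conclude that
$$H^i\big(\mathfrak s;(N(\tau)^\infty\otimes\chi)'\big)=\begin{cases}\tau^*,&i=0,\\0,&i>0,\end{cases}$$
where the isomorphism in degree $0$ is restriction to $\tau$.

By (3), $N(\tau)\otimes\chi$ is free over $U(\mathfrak s_{\mathbb C})$ on $\tau$. So the same description holds for the cohomology of $(N(\tau)\otimes\chi)^*$. Restriction is therefore good, and Lemma 2.3 applies. ∎

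### 3.4. End of the proof

By (i), the $\zeta$-finite vectors of $\omega$ are exactly $\omega_0$. Thus $\operatorname{Hom}_{K'}(\gamma,\omega)$ is a smooth Fréchet representation of $M$ of moderate growth with $K_M$-finite part $L_\gamma$. It is therefore $L_\gamma^\infty$.

By Proposition 3.1 and Lemma 2.2(a), the map
$$C_\bullet(\mathfrak g,K;\omega_0\otimes\pi_0)\to C_\bullet(\mathfrak g,K;\omega\widehat\otimes\pi)$$
is good on every $K'$-isotypic component. In particular $\Theta_i^{\rm alg}(\pi)$ is admissible.

Let $Z_i$ and $B_i$ be the cycles and boundaries of the smooth complex, and let $e_\gamma$ be the isotypic projector. The space $e_\gamma Z_i/e_\gamma B_i$ is finite-dimensional, so $e_\gamma B_i$ is closed. Hence $e_\gamma\overline{B_i}=e_\gamma B_i$. It follows that the $K'$-finite part of $Z_i/\overline{B_i}$ is $\Theta_i^{\rm alg}(\pi)$.

It remains to prove finite generation. Resolve $\pi_0$ by projective modules $U(\mathfrak g_{\mathbb C})\otimes_{U(\mathfrak k_{\mathbb C})}\tau_j$, with $\tau_j$ finite-dimensional. Then $\Theta_i^{\rm alg}(\pi)$ is a subquotient of $(\omega_0\otimes\tau_i)^K$. By (ii) and (3), with $G$ and $G'$ interchanged, this module is finitely generated over the noetherian algebra $U(\mathfrak g'_{\mathbb C})$. So $\Theta_i^{\rm alg}(\pi)$ is finitely generated and admissible. This proves Theorem A. ∎

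*Proof of Corollary A.* An algebraic map as in the statement is the same as a $(\mathfrak g',K')$-map $\Theta_0^{\rm alg}(\pi^\vee)\to\pi_0'$. A continuous one is the same as a continuous $G'$-map from the Hausdorff quotient of $\Theta_0^\infty(\pi^\vee)$ to $\pi'$. That quotient is smooth of moderate growth, so by Theorem A it equals $\Theta_0^{\rm alg}(\pi^\vee)^\infty$. Apply the Casselman–Wallach theorem. ∎

## 4. Proof of Theorem B

In this section $P=K_PS$ and $\mathfrak b$ refer to a minimal parabolic subgroup of $H$. By Lemma 2.2(b), applied to $H$ and to $\pi_0\subset\pi$, it suffices to prove the following.

**Proposition 4.1.** *For every CW representation $\pi$ of $G$ and every irreducible finite-dimensional representation $F$ of $P$, the map $C_\bullet(\mathfrak b;\pi_0\otimes F)\to C_\bullet(\mathfrak b;\pi\otimes F)$ is good.*

### 4.1. A lemma on Hermitian matrices

**Lemma 4.2.** *Let $\varepsilon,u\in\mathbb C^N$ be orthonormal, let $Y=r(\varepsilon u^*+u\varepsilon^*)$ with $r>0$, and let $Z_0$ be Hermitian. Then $Y+iZ_0$ and the compression of $e^YZ_0e^{-Y}$ to $\varepsilon^\perp$ are not both nilpotent.*

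*Proof.* Suppose they are. For real $t$ outside the spectrum of $Z_0$, put
$$p=\det(t-Z_0),\quad R=(t-Z_0)^{-1},\quad \alpha=\varepsilon^*R\varepsilon,\quad \beta=u^*Ru,\quad \gamma=\varepsilon^*Ru .$$
The functions $p,\alpha,\beta$ are real.

Since $Z_0-iY$ is nilpotent, the determinant formula for a rank two perturbation gives
$$t^N=p\,\big(1+2ir\operatorname{Re}\gamma+r^2(\alpha\beta-|\gamma|^2)\big).\tag{5}$$
Put $c=\cosh r$ and $s=\sinh r$, so that $e^{\pm Y}\varepsilon=c\varepsilon\pm su$. Cramer's rule and nilpotency of the compression give
$$t^{N-1}=p\,\varepsilon^*e^YRe^{-Y}\varepsilon=p\,\big(c^2\alpha-s^2\beta-2ics\operatorname{Im}\gamma\big).\tag{6}$$
The imaginary parts of (5) and (6) show that $\gamma\equiv0$. So the $Z_0$-cyclic subspaces generated by $\varepsilon$ and $u$ are orthogonal.

Let $p_1,p_2$ be the characteristic polynomials of $Z_0$ on these subspaces. Then $p_1p_2$ divides $p$ and has degree $m\ge2$. By the spectral theorem, $\alpha=q_1/p_1$ and $\beta=q_2/p_2$ in lowest terms, with real polynomials $q_1,q_2$. Equations (5) and (6) now force
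$$p_1p_2+r^2q_1q_2=t^m,\qquad c^2q_1p_2-s^2p_1q_2=t^{m-1}.$$
At $t=0$ these are homogeneous linear equations for the nonzero vector $(p_2(0),q_2(0))$. Their determinant is $-s^2p_1(0)^2-r^2c^2q_1(0)^2\ne0$, a contradiction. ∎

### 4.2. Results used

Proposition 4.1 concerns only Lie algebra actions, so we replace $G$ by its identity component. Let $\mathbf G$ be the connected complex reductive group with Lie algebra $\mathfrak g_{\mathbb C}$ obtained by complexifying $G$. Let $\mathbf K$ and $\mathbf B$ be its connected subgroups with Lie algebras $\mathfrak k_{\mathbb C}$ and $\mathfrak b_{\mathbb C}$.

A subgroup is *spherical* if it has an open orbit on the flag variety of $\mathbf G$. The group $\mathbf K$ and all parabolic subgroups are spherical. So is $\mathbf B$: a Borel subgroup of the complexification of $H$ has an open orbit, which is the geometric form of the classical multiplicity-free branching laws.

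We use three known theorems.

**(R) Regularity** [Li1, §5]. Let $\mathbf L_1,\mathbf L_2$ be spherical subgroups, acting on $\mathbf G$ on the left and right. Suppose a finitely generated algebraic $D_{\mathbf G}$-module is locally $Z(\mathfrak g_{\mathbb C})$-finite. Suppose also that it is $\mathbf L_1\times\mathbf L_2$-equivariant up to twist by a Lie algebra character trivial on the unipotent radical (that is, *monodromic*). Then it is regular holonomic.

**(S) Solutions** [K1, §8], [KK, Ch. VI]. Let $\mathcal M$ be a bounded complex with regular holonomic cohomology on a complexification of a real analytic manifold $X$. Then $R\mathcal Hom_{\mathcal D}(\mathcal M,-)$ turns each of these maps into an isomorphism:

- distributions $\to$ hyperfunctions;
- real analytic functions $\to C^\infty$ functions;
- convergent $\to$ formal power series at a point.

The cohomology in the last case is finite-dimensional.

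**(G) Maximal globalization** [Sc], [KSd], [K2]. Let $\pi$ be a principal series representation and $\pi^{\rm an}$ its space of real analytic sections. Let $G$ act on $C^\infty(G)$ by right translation. Then
$$\operatorname{Ext}^i_{\mathfrak g,K}(\pi_0,C^\infty(G))=0\qquad(i>0),$$
and taking matrix coefficients identifies $(\pi^{\rm an})'$ with $\operatorname{Hom}_{\mathfrak g,K}(\pi_0,C^\infty(G))$.

Statement (G) is often given for semisimple groups. It extends to our groups because $\pi$ has a central character and $\partial_t-c$ is surjective on smooth functions along a split central factor.

### 4.3. Two regular holonomic systems

Let $Q$ be a minimal parabolic subgroup of $G$, with complexification $\mathbf Q$. We consider two kinds of $\mathfrak g$-module $W$:

- a Harish-Chandra module, in which case we put $\mathbf L=\mathbf K$;
- a generalized Verma module induced from an irreducible finite-dimensional representation of $Q$, in which case we put $\mathbf L=\mathbf Q$.

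In both cases $W$ is finitely generated and $Z(\mathfrak g_{\mathbb C})$-finite. It is an algebraic representation of $\mathbf L$ up to twist by a Lie algebra character trivial on the unipotent radical. Likewise $F|_{\mathfrak b}$ is a direct sum of such twists of algebraic representations of $\mathbf B$. We treat one summand at a time and still call it $F$.

Embed $U(\mathfrak g_{\mathbb C})$ in $D_{\mathbf G}$ as the left invariant operators. Let $\mathfrak b$ act on $D_{\mathbf G}$ by right multiplication with right invariant vector fields. Define a bounded complex of left $D_{\mathbf G}$-modules by
$$\mathcal M(W)=C_\bullet\big(\mathfrak b;(D_{\mathbf G}\otimes_{U(\mathfrak g_{\mathbb C})}W)\otimes F\big).$$
For a sheaf $\mathcal F$ of functions or generalized functions on $G$,
$$\mathcal Hom_{\mathcal D}(\mathcal M(W),\mathcal F)=C^\bullet\big(\mathfrak b;\mathcal Hom_{\mathfrak g}(W,\mathcal F)\otimes F^*\big),$$
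where $\mathfrak b$ acts on $\mathcal F$ by left translation.

**Lemma 4.3.** *The homology modules of $\mathcal M(W)$ are regular holonomic. Their characteristic varieties consist of nilpotent covectors that annihilate the $\mathbf B\times\mathbf L$-orbits.*

*Proof.* The homology modules are finitely generated, since $D_{\mathbf G}$ is noetherian.

The $\mathfrak g$-module $D_{\mathbf G}\otimes_{U(\mathfrak g_{\mathbb C})}W=\mathbb C[\mathbf G]\otimes W$ is a sum of tensor products of $W$ with finite-dimensional modules. By Kostant's theorem it is locally $Z(\mathfrak g_{\mathbb C})$-finite. The same then holds for the homology modules.

The group $\mathbf B\times\mathbf L$ acts algebraically on the complex, by translation on $D_{\mathbf G}$ and by its untwisted actions on the other factors. For $\mathbf L$, the derivative of this action differs from the action through $D_{\mathbf G}$ by the twisting character. For $\mathbf B$, it differs by the twisting character and the natural action of $\mathfrak b$ on its Chevalley–Eilenberg complex. The latter action is null-homotopic. So the homology is monodromic, and (R) applies.

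Finally, choose a finite-dimensional generating space of a homology module that is stable under $Z(\mathfrak g_{\mathbb C})$ and $\mathbf B\times\mathbf L$. The associated graded module is killed by the symbols of the orbit vector fields and by all homogeneous invariant polynomials of positive degree. This gives the last assertion. ∎

### 4.4. Proof of Proposition 4.1

By Lemma 2.1 and the subrepresentation theorem, we may assume that $\pi$ is induced from an irreducible finite-dimensional representation of $Q$. By Lemma 2.3, it suffices to show that the restriction maps
$$H^*(\mathfrak b;\pi'\otimes F^*)\to H^*(\mathfrak b;(\pi^{\rm an})'\otimes F^*)\to H^*(\mathfrak b;\pi_0^*\otimes F^*)\tag{7}$$
are isomorphisms of finite-dimensional spaces.

**Step 1: the first map.** The spaces $\pi'$ and $(\pi^{\rm an})'$ are the distribution and hyperfunction sections of a bundle $G\times_QE$ over $G/Q$, with $E$ irreducible.

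The Chevalley–Eilenberg complex of $\mathfrak b$ on sections of this bundle, tensored with $F^*$, is a complex of analytic differential operators. It is thus the solution complex of a bounded complex of locally free $\mathcal D$-modules on a complexification of $G/Q$. The pullback of this complex along $G\to G/Q$ is the analytification of $\mathcal M(W)$, where $W$ is the generalized Verma module induced from $E^*$.

Regular holonomicity can be checked after pullback by a surjective submersion. So Lemma 4.3 and (S) show that the distribution and hyperfunction complexes of sheaves are quasi-isomorphic. Their terms are soft. Taking global sections shows that the first map of (7) is an isomorphism.

**Step 2: the second map is restriction to a stalk.** Let $X=G/K$, with base point $o$. The complex $\mathcal M(\pi_0)$ descends to a complex $\mathcal M$ on $\mathbf G/\mathbf K$ with regular holonomic homology. Put
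$$\mathcal S=R\mathcal Hom_{\mathcal D}(\mathcal M,\mathcal O^{\rm an})|_X .$$

Choose a resolution of $\pi_0$ by modules $R_j=U(\mathfrak g_{\mathbb C})\otimes_{U(\mathfrak k_{\mathbb C})}\tau_j$, with $\tau_j$ finite-dimensional. The algebra $D_{\mathbf G}$ is free over $U(\mathfrak g_{\mathbb C})$, and $D_{\mathbf G}\otimes_{U(\mathfrak g_{\mathbb C})}R_j$ descends to a locally free $\mathcal D$-module. So derived solutions of $\mathcal M$ are computed by the double complex
$$C^\bullet\big(\mathfrak b;\{\text{sections of }G\times_K\tau_\bullet^*\}\otimes F^*\big).$$

Global $C^\infty$ sections of $G\times_K\tau_j^*$ form the space $\operatorname{Hom}_{\mathfrak g,K}(R_j,C^\infty(G))$. Sheaves of $C^\infty$ sections are soft, so (S) and (G) give
$$H^*(X,\mathcal S)=H^*(\mathfrak b;(\pi^{\rm an})'\otimes F^*).$$
Formal sections at $o$ form the $\mathfrak g$-module $R_j^*$, and $R_\bullet^*$ resolves $\pi_0^*$. So (S) also gives
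$$H^*(\mathcal S_o)=H^*(\mathfrak b;\pi_0^*\otimes F^*),$$
and this space is finite-dimensional.

The Taylor map sends $T\in\operatorname{Hom}_{\mathfrak g,K}(R_j,C^\infty(G))$ to the functional $v\mapsto T(v)(1)$. Hence the second map of (7) is induced by
$$R\Gamma(X,\mathcal S)\to\mathcal S_o.\tag{8}$$

**Step 3: the microsupport.** Use the standard matrix realization $G\subset GL_N(\mathbb C)$, which is stable under conjugate transpose. In it, $H$ acts on $\varepsilon^\perp$ and fixes a unit basis vector $\varepsilon$. For the form $\operatorname{Re}\operatorname{tr}(YZ)$, the orthogonal projection $\mathfrak g\to\mathfrak h$ is compression to $\varepsilon^\perp$. This form identifies $T^*_{go}X$ with $\operatorname{Ad}(g)\mathfrak p$.

By Lemma 4.3, a characteristic covector of $\mathcal M$ at $go$ has the form
$$Y+iZ\ \text{ nilpotent in }\mathfrak g_{\mathbb C},\qquad Y,Z\in\operatorname{Ad}(g)\mathfrak p\cap\mathfrak b^\perp.\tag{9}$$
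If $Y=0$, then $Z$ is both nilpotent and semisimple, so $Z=0$. Thus $X$ is non-characteristic. By [KS, Thm. 11.3.3 and Prop. 5.4.13], every covector in the microsupport $SS(\mathcal S)$ is the real part $Y$ of a covector (9).

Let $\mathfrak r$ be the orthogonal complement of $\mathfrak p\cap\mathfrak h$ in $\mathfrak p$. We claim that
$$(e^Yo,\,Y)\notin SS(\mathcal S)\qquad\text{for }0\ne Y\in\mathfrak r.\tag{10}$$

Otherwise (9) holds with $Z=e^YZ_0e^{-Y}$ for a Hermitian matrix $Z_0$. Extend $\mathfrak g\subset\mathfrak{gl}_N(\mathbb C)$ complex linearly to $\mathfrak g_{\mathbb C}$. Applying this representation and conjugating by $e^{-Y}$ shows that the matrix $Y+iZ_0$ is nilpotent. In particular $\operatorname{tr}Y=0$.

The matrix $Y$ is Hermitian and its compression to $\varepsilon^\perp$ is zero. So $Y=r(\varepsilon u^*+u\varepsilon^*)$ for a unit vector $u\perp\varepsilon$ and some $r>0$.

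The compression of $Z$ lies in $\mathfrak h$ and is orthogonal to the parabolic subalgebra $\mathfrak b$. It therefore lies in $\mathfrak n$ and is nilpotent. This contradicts Lemma 4.2 and proves (10).

**Step 4: propagation.** By the Mostow and Iwasawa decompositions,
$$S\times\mathfrak r\to X,\qquad (s,Y)\mapsto se^Yo,$$
is a diffeomorphism. Let $f:X\to\mathfrak r$ be the projection.

By (9), $SS(\mathcal S)$ annihilates the tangent spaces of the fibres of $f$. These fibres are copies of the Euclidean space $S$. So $\mathcal S=f^{-1}\mathcal T$ with $\mathcal T=Rf_*\mathcal S$, and $SS(\mathcal S)$ is the pullback of $SS(\mathcal T)$ [KS, Props. 5.4.5 and 2.7.8].

The function $\varphi(Y)=|Y|^2/2$ is proper on $\mathfrak r$. Its pullback to $X$ is half the squared distance from the totally geodesic submanifold $S\cdot o$. The differential of this pullback at $e^Yo$ is $Y$. By (10), $d\varphi(Y)\notin SS(\mathcal T)$ for all $Y\ne0$.

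The microlocal Morse lemma [KS, Cor. 5.4.19] now gives
$$R\Gamma(\mathfrak r,\mathcal T)\cong R\Gamma(\{\varphi<a\},\mathcal T)\qquad\text{for all }a>0.$$
Letting $a\to0$ shows that (8) is an isomorphism. This proves Proposition 4.1, and hence Theorem B. ∎

*Proof of Corollary B.* Apply Theorem B with $i=0$ to $\pi$ and $\sigma^\vee$, and take duals. The dimension bound then follows from the multiplicity one theorem for CW representations [SZ1], [AG]. ∎

## References

- [AG] A. Aizenbud, D. Gourevitch, *Multiplicity one theorem for $(GL_{n+1}(\mathbb R),GL_n(\mathbb R))$*, Selecta Math. 15 (2009).
- [APS] J. Adams, D. Prasad, G. Savin, *Euler–Poincaré characteristic for the oscillator representation*, Progr. Math. 323 (2017).
- [BD] E. van den Ban, P. Delorme, *Quelques propriétés des représentations sphériques pour les espaces symétriques réductifs*, J. Funct. Anal. 80 (1988).
- [BS] Y. Bao, B. Sun, *Coincidence of algebraic and smooth theta correspondences*, Represent. Theory 21 (2017).
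- [BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.
- [CC] *A proof of Casselman's comparison conjecture*, arXiv:2611.25367.
- [CS] Y. Chen, B. Sun, *Schwartz homologies of representations of almost linear Nash groups*, J. Funct. Anal. 280 (2021).
- [CZ] R. Chen, J. Zou, *Big Theta equals small theta generically*, arXiv preprint, 2023.
- [FØ] J. Frahm, B. Ørsted, *The compact picture of symmetry breaking operators for rank one orthogonal and unitary groups*, arXiv:1404.1171.
- [FW] J. Frahm, C. Weiske, *Symmetry breaking operators for line bundles over real projective spaces*, arXiv:1712.06344.
- [GW] Z. Geng, K. Wu, *Multiplicity one property for archimedean theta correspondence*, arXiv:2609.26630.
- [GX] Z. Geng, H. Xue, *Casselman–Wallach property for homological theta lifting*, arXiv:2601.14832.
- [Ho] R. Howe, *Transcending classical invariant theory*, J. Amer. Math. Soc. 2 (1989).
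- [HT] H. Hecht, J. Taylor, *A remark on Casselman's comparison theorem*, Progr. Math. 158 (1998).
- [K1] M. Kashiwara, *The Riemann–Hilbert problem for holonomic systems*, Publ. RIMS 20 (1984).
- [K2] M. Kashiwara, *Equivariant derived category and representation of real semisimple Lie groups*, Lecture Notes in Math. 1931 (2008).
- [KK] M. Kashiwara, T. Kawai, *On holonomic systems of microdifferential equations III*, Publ. RIMS 17 (1981).
- [KS] M. Kashiwara, P. Schapira, *Sheaves on manifolds*, Springer, 1990.
- [KSd] M. Kashiwara, W. Schmid, *Quasi-equivariant D-modules, equivariant derived category, and representations of reductive Lie groups*, Progr. Math. 123 (1994).
- [Ko] T. Kobayashi, *Shintani functions, real spherical manifolds, and symmetry breaking operators*, Dev. Math. 37 (2014).
- [KrS] B. Krötz, R. Stanton, *Holomorphic extensions of representations I*, Ann. of Math. 159 (2004).
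- [Li1] W.-W. Li, *On the regularity of D-modules generated by relative characters*, Transform. Groups 27 (2022); arXiv:1905.08135.
- [Li2] W.-W. Li, *Higher localization and higher branching laws*, arXiv:2207.08994.
- [Ma] T. Matsuki, *Stein extensions of Riemann symmetric spaces and some generalization*, J. Lie Theory 13 (2003).
- [Sa] I. Satake, *Algebraic structures of symmetric domains*, Princeton, 1980.
- [Sc] W. Schmid, *Boundary value problems for group invariant differential equations*, Astérisque, hors série (1985).
- [SZ1] B. Sun, C.-B. Zhu, *Multiplicity one theorems: the Archimedean case*, Ann. of Math. 175 (2012).
- [SZ2] B. Sun, C.-B. Zhu, *Local theta correspondence: the basic theory*, arXiv:2006.04023.
- [Wa] N. Wallach, *Real reductive groups I, II*, Academic Press, 1988 and 1992.
- [WZ] K. Wu, H. Zhang, *Archimedean Bernstein–Zelevinsky theory and homological branching laws*, arXiv:2509.08719.
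- [Zh] C.-B. Zhu, *Lectures on local theta correspondence*, arXiv:2511.07849.
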